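\documentclass[10pt]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\DR}{\overline{\mathbb D}_R}
\newcommand{\T}{\mathbf T}
\newcommand{\zb}{\overline z}
\DeclareMathOperator{\QD}{QD}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{cora}{Corollary A}
\newtheorem*{corc}{Corollary C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title{Minimal surfaces and the convexity problem for Teichm\"uller spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no infinite dimensional Teichm\"uller space is biholomorphic to a convex domain in a complex Banach space. For the universal Teichm\"uller space, this answers a question attributed to Sullivan. The obstruction is the instability of the Enneper surface, read through the new main inequality. In every finite dimension at least five, the same obstruction gives non-convex Teichm\"uller balls of every radius through every point.
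\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be a hyperbolic Riemann surface, of finite or infinite type, and let $\T(S)$ be its Teichm\"uller space. The Bers embedding realizes $\T(S)$ as a bounded domain in a complex Banach space. The convexity problem asks whether, when the complex dimension is at least two, some other holomorphic embedding realizes $\T(S)$ as a convex domain. Krushkal records the problem in this generality in \cite{Kr}, and attributes it to Royden in finite dimensions and to Sullivan for the universal Teichm\"uller space $\T(\D)$. For closed surfaces, the negative answer is also known as Siu's conjecture \cite{Siu}.

Markovi\'c proved Siu's conjecture in \cite{M0}, by showing that the Carath\'eodory and Kobayashi metrics differ; on a convex domain they agree, by Lempert's theorem. With Gekhtman in \cite{GM}, he treated all finite dimensional Teichm\"uller spaces of dimension at least two. Gupta and Seshadri excluded locally strictly convex boundary points for closed surfaces \cite{GS}. These arguments use Dehn twists or the dynamics of the mapping class group of a surface of finite type. For $\T(\D)$, Krushkal excluded bounded convex domains in uniformly convex Banach spaces \cite{Kr}. As far as we know, the infinite dimensional problem has otherwise remained open. In this paper we solve it, using the self-maps variations that Markovi\'c and Sagman introduced in \cite{MS} to destabilize minimal surfaces.

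\subsection{Convex domains}
A complex manifold $M$ is a holomorphic retract of a domain $\Omega$ if there are holomorphic maps $\iota:M\to\Omega$ and $\pi:\Omega\to M$ with $\pi\circ\iota=\mathrm{id}$. We do not require domains to be bounded.

\begin{thma}
Suppose that $5\leq\dim\T(S)\leq\infty$. Then $\T(S)$ is not a holomorphic retract of a convex domain in a complex Banach space. In particular, no infinite dimensional Teichm\"uller space is biholomorphic to such a domain.
\end{thma}

Together with \cite{M0} and \cite{GM} in dimensions $2$, $3$ and $4$, Theorem A shows that a Teichm\"uller space is biholomorphic to a convex domain if and only if its dimension is at most one. If we take the convex domain to be the unit ball of Beltrami forms, we recover, in our range of dimensions, Earle's theorem that the projection to $\T(S)$ has no holomorphic section \cite{E1}.

The proof also applies to two subspaces of $\T(\D)$ that carry their own complex structures.

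\begin{cora}
Neither the Weil-Petersson Teichm\"uller space nor the Teichm\"uller space of symmetric circle homeomorphisms is biholomorphic to a convex domain in a complex Banach space.
\end{cora}

\subsection{Balls in the Teichm\"uller metric}
In a convex model of $\T(S)$, all Teichm\"uller balls would be convex. We show that this is impossible for a local reason, which has nothing to do with the coordinates being holomorphic. By a $C^1$ chart at $X$ we mean a $C^1$ diffeomorphism $\Psi$ from an open neighbourhood $U$ of $X$ onto an open subset of a real Banach space.

\begin{thmb}
Suppose that $5\leq\dim\T(S)\leq\infty$. For every $X\in\T(S)$ and every $\ell>0$, there are closed Teichm\"uller balls $B_1,B_2,B_3$ of radius $\ell$, with centers at distance $\ell$ from $X$, such that for every $C^1$ chart $(U,\Psi)$ at $X$, the set
$$\Psi(U\cap B_1\cap B_2\cap B_3)$$
is not star-shaped about $\Psi(X)$.
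\end{thmb}

In finite dimensions, taking normal coordinates shows that there is no smooth Riemannian metric for which these three balls are all convex. There is also a consequence for the Teichm\"uller metric itself. Call a set geodesically convex if it contains the Teichm\"uller geodesic between any two of its points. Lenzhen and Rafi proved that balls are quasi-convex \cite{LR}, and Fortier Bourque and Rafi proved that non-convex balls exist in every finite dimension at least two \cite{FBR}. We find them everywhere and at all scales.

\begin{thmc}
Suppose that $5\leq\dim\T(S)<\infty$. For every $X\in\T(S)$ and every $\ell>0$, there is a closed ball of radius $\ell$ that has $X$ on its boundary and is not geodesically convex.
\end{thmc}

A circumcenter of a finite set is the center of a smallest closed ball containing the set, and the radius of that ball is the circumradius.

\begin{corc}
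If $5\leq\dim\T(S)<\infty$, then there are triples of points in $\T(S)$ of arbitrarily small circumradius that have more than one circumcenter.
\end{corc}

\begin{remark}
Small balls are convex in a smooth and strongly convex Finsler manifold. There is no conflict with Theorem C, since the Teichm\"uller metric does not have this regularity (see \cite{Ro}). Our balls are built from quadratic differentials that have, or nearly have, double zeros, which is where the regularity breaks down.
\end{remark}

\subsection{The Enneper surface}
Let $\phi_1,\dots,\phi_n$ be integrable holomorphic quadratic differentials with sum zero, and let $\mu_1,\dots,\mu_n$ be Beltrami forms that represent one point of $\T(S)$. The new main inequality of \cite{M1} and \cite{M2} reads
\begin{equation}\label{nmi}
\re\sum_{j=1}^n\int_S\frac{\phi_j\mu_j}{1-|\mu_j|^2}\leq\sum_{j=1}^n\int_S\frac{|\phi_j||\mu_j|^2}{1-|\mu_j|^2}.
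\end{equation}
The idea of \cite{MS} is to vary a minimal disk by precomposing each coordinate function with its own quasiconformal map, the maps being tied together only on the boundary. Instability then becomes a failure of (\ref{nmi}) for the Hopf differentials of the coordinates. For the Enneper surface, the boundary variation $1/z$ does the job \cite[Corollary D]{MS}.

Our starting point is that, for $\kappa=\coth 2\ell$, the pointwise inequality
\begin{equation}\label{pw}
\re(\phi\mu)\geq\kappa|\phi||\mu|^2
\end{equation}
places $[\mu]$ in the ball of radius $\ell$ that has inward conormal $\phi$ at the basepoint. If three convex sets have conormals summing to zero at a common boundary point, then their intersection lies in a hyperplane. So, to rule out convexity, we look for a failure of (\ref{nmi}) that occurs in each of three summands and at each point of the surface.

In Section \ref{balls} we show that a certain integrated second order condition is enough for this, because the gain can be redistributed by solving a divergence equation. In Section \ref{enn} we verify the condition for the Enneper surface, and move the Enneper data into a small disk on $S$. The theorems are proved in Section \ref{conv}.

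Several ingredients are borrowed. The second variation and the use of the log cut-off trick come from \cite{M2} and \cite{MS}. Passing instability to nearby quadratic differentials is a theme of \cite{M2} and \cite{MSS}. The fact that the positive term in the second variation can be beaten on large disks is used in \cite{MS} and, systematically, by Sagman and Thalmaier \cite{ST}. What we add is the pointwise form of the instability, its presence on every Riemann surface with enough moduli, and the link with convexity.

\begin{remark}
The number five is the dimension of the space of quartic polynomials, which contains the Hopf differentials of the Enneper surface. We do not prove Theorems B and C in dimensions $2$, $3$ and $4$. We also make no claim about the Carath\'eodory metric, which plays no role in the proofs.
\end{remark}

\section{Preliminaries}

\subsection{Teichm\"uller spaces}\label{teich}
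The material in this subsection is classical, and our general reference is \cite{GL}. Let $L_1^\infty(S)$ be the open unit ball of Beltrami forms on $S$. For $\mu\in L_1^\infty(S)$, let $f^\mu:S\to S^\mu$ be a quasiconformal map with Beltrami form $\mu$. Two forms $\mu$ and $\nu$ are equivalent if there is a conformal map $c:S^\mu\to S^\nu$ such that $(f^\nu)^{-1}\circ c\circ f^\mu$ is homotopic to the identity relative to the ideal boundary. The set of classes $[\mu]$ is $\T(S)$. We write $\QD(S)$ for the space of integrable holomorphic quadratic differentials, with the $L^1$ norm.

The space $\T(S)$ is a complex Banach manifold. The projection $\mu\mapsto[\mu]$ is holomorphic, and it has a local holomorphic section sending $[0]$ to $0$. The kernel of its derivative at $0$ is the annihilator of $\QD(S)$. Hence, if $\dot\mu$ represents a tangent vector $V$ at $[0]$, the pairing
$$\langle\phi,V\rangle=\int_S\phi\dot\mu,\qquad\phi\in\QD(S),$$
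is well defined. The spaces $\T(S)$ and $\QD(S)$ have the same finite dimension when $S$ is a closed surface with finitely many punctures. Otherwise both are infinite dimensional.

The Teichm\"uller distance is
$$d_T([\mu],[\nu])=\frac12\log\min_{\mu'\in[\mu]}K(f^{\mu'}\circ(f^\nu)^{-1}),$$
where $K$ is the maximal dilatation. The map $f^\nu$ induces a biholomorphic isometry $\T(S^\nu)\to\T(S)$ taking $[0]$ to $[\nu]$, so any point can be made the basepoint. We use two further results, valid for every hyperbolic $S$.

\begin{thm}[Royden \cite{Ro}, Gardiner \cite{Ga}]\label{royden}
The Kobayashi distance on $\T(S)$ is $d_T$. In particular, every holomorphic map $g:\D\to\T(S)$ satisfies $d_T(g(0),g(\tanh\ell))\leq\ell$ for all $\ell>0$.
\end{thm}

\begin{thm}[Reich-Strebel, see {\cite[Chapter 4]{GL}}]\label{RS}
For $\lambda\in L_1^\infty(S)$ and non-zero $q\in\QD(S)$,
$$e^{-2d_T([0],[\lambda])}\int_S|q|\leq\int_S|q|\,\frac{\big|1-\lambda q/|q|\big|^2}{1-|\lambda|^2}.$$
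\end{thm}

\subsection{Variations supported in a disk}
Let $\D_R=\{|z|<R\}$. When $\DR$ is identified with a closed disk inside a coordinate chart of $S$, we use the same letter for a differential and for its coefficient in the coordinate $z$. Integrals over $\D_R$ are taken against $dxdy$. For $\phi$ holomorphic and $u$ smooth on $\DR$, Stokes' theorem gives
\begin{equation}\label{stokes}
\int_{\D_R}\phi u_{\zb}=\frac1{2i}\int_{\partial\D_R}\phi u\,dz.
\end{equation}

\begin{lem}\label{equiv}
Let $\DR\subset S$ be a coordinate disk, and let $f_1,f_2:\DR\to\C$ be smooth orientation preserving embeddings that agree on $\partial\D_R$. Then their Beltrami forms $\mu_1,\mu_2$, extended by zero to $S$, are equivalent.
\end{lem}
\begin{proof}
The two images are the same Jordan domain. Extend $g=f_2^{-1}\circ f_1$ to $S$ by the identity. Then $g$ is quasiconformal, and it is homotopic to the identity by a homotopy supported in $\DR$. The Beltrami form of $f^{\mu_2}\circ g$ is $\mu_1$.
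\end{proof}

\begin{lem}\label{div}
Let $Z\subset\D_R$ be finite, and let $g:\DR\to\R$ be a smooth function that vanishes near $Z$ and has integral zero. There is a smooth $w:\DR\to\C$ that vanishes on $\partial\D_R$ and near $Z$, and satisfies $\re w_{\zb}=g$.
\end{lem}
\begin{proof}
Every real $1$-form can be written uniquely as $\theta=\im(w\,dz)$, and then $d\theta=2\re(w_{\zb})\,dx\wedge dy$. In polar coordinates $(\rho,\vartheta)$ near the boundary, set
$$\theta_0=\Big(\int_R^\rho 2g(ue^{i\vartheta})\,u\,du\Big)d\vartheta.$$
This form is zero at every boundary point, and $d\theta_0=2g\,dx\wedge dy$. Multiply it by a cut-off function that is $1$ near $\partial\D_R$ and is supported in a collar disjoint from $Z$, and keep the name $\theta_0$. Then $2g\,dx\wedge dy-d\theta_0$ has compact support in the connected surface $\D_R\setminus Z$ and has integral zero. It is therefore $d\theta_1$ for some $\theta_1$ with compact support in $\D_R\setminus Z$. We take $\theta=\theta_0+\theta_1$.
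\end{proof}

\section{Balls and the new main inequality}\label{balls}
In this section we fix $\ell>0$ and set
$$r=\tanh\ell,\qquad\kappa=\frac{1+r^2}{2r}=\coth 2\ell.$$

\subsection{Balls through the basepoint}
For non-zero $\phi\in\QD(S)$, let $B(\phi,\ell)$ be the closed ball of radius $\ell$ centered at $[r|\phi|/\phi]$. By Theorem \ref{RS} with $q=\phi$, the center is at distance exactly $\ell$ from $[0]$.

\begin{prop}\label{ball}
Let $\mu\in L_1^\infty(S)$.
\begin{enumerate}
\item If (\ref{pw}) holds almost everywhere, then $[\mu]\in B(\phi,\ell)$.
\item If $[\mu]\in B(\phi,\ell)$, then
$$\re\int_S\frac{\phi\mu}{1-|\mu|^2}\geq-\int_S\frac{|\phi||\mu|^2}{1-|\mu|^2}.$$
\end{enumerate}
\end{prop}
\begin{proof}
Set $\nu=r|\phi|/\phi$. Away from the zeros of $\phi$, take local coordinates $w$ with $\phi=dw^2$. In these coordinates, the coefficient of $\mu$ is the function $m=\mu\phi/|\phi|$. The functions $w'=w+r\overline w$ are holomorphic coordinates on $S^\nu$, and $\phi'=(dw')^2\in\QD(S^\nu)$ is the terminal differential of the Teichm\"uller map $f^\nu$. The area form $|\phi'|$ pulls back to $(1-r^2)|\phi|$. In the coordinate $w'$, the Beltrami coefficient of $f^\mu\circ(f^\nu)^{-1}$ is
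$$\lambda=\frac{m-r}{1-rm}.$$
Expanding the squares,
\begin{equation}\label{lambda}
r^2-|\lambda|^2=\frac{2r(1-r^2)}{|1-rm|^2}\big(\re m-\kappa|m|^2\big).
\end{equation}
Thus (\ref{pw}) says that $|\lambda|\leq r$, which proves (1).

For (2), we apply Theorem \ref{RS} on $S^\nu$ with $q=-\phi'$. Since
$$\frac{|1+\lambda|^2}{1-|\lambda|^2}=\frac{1-r}{1+r}\cdot\frac{|1+m|^2}{1-|m|^2}=e^{-2\ell}\frac{|1+m|^2}{1-|m|^2}$$
and $d_T([\nu],[\mu])\leq\ell$, we obtain
$$0\leq\int_S|\phi|\Big(\frac{|1+m|^2}{1-|m|^2}-1\Big)=2\int_S|\phi|\,\frac{\re m+|m|^2}{1-|m|^2}.\qedhere$$
\end{proof}

\begin{lem}\label{support}
If $c:[0,1]\to\T(S)$ is a $C^1$ path in $B(\phi,\ell)$ with $c(0)=[0]$, then $\re\langle\phi,c'(0)\rangle\geq0$.
\end{lem}
\begin{proof}
Using a local section, write $c(u)=[\mu_u]$ with $\mu_u=u\dot\mu+o(u)$ in $L^\infty$. Apply Proposition \ref{ball}(2) to $\mu_u$, divide by $u$, and let $u\to0^+$.
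\end{proof}

\subsection{From the second variation to a pointwise inequality}
We say that $(\phi_1,\phi_2,\phi_3)$ is a minimal triple on $\DR$ if the $\phi_j$ are holomorphic near $\DR$, have no zeros on $\partial\D_R$, and sum to zero, and if $\phi_1$ and $\phi_2$ are linearly independent over $\R$. For a smooth function $\xi:\DR\to\C$, set
$$\mathcal G_\kappa(\phi,\xi)=\re\int_{\D_R}\phi\,\xi_z\xi_{\zb}+\kappa\int_{\D_R}|\phi||\xi_{\zb}|^2.$$

\begin{defn}\label{destab}
A $\kappa$-destabilizing variation of a minimal triple consists of smooth functions $\xi_1,\xi_2,\xi_3:\DR\to\C$ such that
\begin{enumerate}
\item[(a)] $\xi_1=\xi_2=\xi_3$ on $\partial\D_R$,
\item[(b)] $\xi_j$ vanishes near the zeros of $\phi_j$,
\item[(c)] $\re(\phi_j(\xi_j)_{\zb})=0$ at every point, and
\item[(d)] $\sum_j\mathcal G_\kappa(\phi_j,\xi_j)<0$.
\end{enumerate}
\end{defn}

With $1$ in place of $\kappa$, conditions (a) and (d) express the failure of the infinitesimal new main inequality of \cite{MS}. Condition (c) says that (\ref{pw}) holds to first order with equality. The next proposition shows that no pointwise assumption is needed at second order.

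\begin{prop}\label{upgrade}
Let $(\xi_j)$ be a $\kappa$-destabilizing variation of a minimal triple $(\phi_j)$. There are smooth functions $\eta_1,\eta_2,\eta_3,\sigma:\DR\to\C$ and $t_0>0$ such that the maps
$$f_j^{t,s}(z)=z+t\xi_j(z)+t^2\eta_j(z)+s\sigma(z),\qquad t,s\in\R,$$
and their Beltrami coefficients $\mu_j^{t,s}$ have the following properties.
\begin{enumerate}
\item The three maps agree on $\partial\D_R$, and $\re\int_{\D_R}\phi_1\sigma_{\zb}=1$.
\item If $0<t<t_0$ and $|s|\leq t^3$, then
$$\re(\phi_j\mu_j^{t,s})>\kappa|\phi_j||\mu_j^{t,s}|^2$$
at every point of $\DR$ at which $\phi_j\neq0$.
\end{enumerate}
\end{prop}
\begin{proof}
We first share the gain in (d) among the three indices. Let $N$ be a closed collar of $\partial\D_R$ that contains no zero of any $\phi_j$. On smooth functions $u:\DR\to\C$ supported in $N$, consider the $\R$-linear map
$$u\mapsto\Big(\re\int_{\D_R}\phi_1u_{\zb},\ \re\int_{\D_R}\phi_2u_{\zb}\Big)\in\R^2.$$
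The boundary values of $u$ are arbitrary, and no non-trivial real combination of $\phi_1$ and $\phi_2$ vanishes identically on $\partial\D_R$. By (\ref{stokes}), the map is onto. In particular, we can choose $\sigma$ supported in $N$ as in (1).

By (d), there is $\delta>0$ such that the three numbers
$$e_j=\mathcal G_\kappa(\phi_j,\xi_j)+\delta\int_{\D_R}|\phi_j|^2$$
sum to zero. Choose $\tau$ supported in $N$ with $\re\int_{\D_R}\phi_j\tau_{\zb}=e_j$ for $j=1,2$. Because $\sum_j\phi_j=0$, the same equation holds for $j=3$.

Next we spread the gain over the disk. By cutting off the conjugate of a primitive of $\phi_j$, we get a smooth function $\beta_j$, compactly supported in $\D_R$, with $(\beta_j)_{\zb}=\overline{\phi_j}$ near the zeros of $\phi_j$. Set
$$g_j=\re\big(\phi_j(\xi_j)_z(\xi_j)_{\zb}\big)+\kappa|\phi_j||(\xi_j)_{\zb}|^2+\delta|\phi_j|^2-\re\big(\phi_j(\tau+\delta\beta_j)_{\zb}\big).$$
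By (b), the function $g_j$ vanishes near the zeros of $\phi_j$, and so it is smooth. Its integral is zero, by the choice of $\tau$ and by (\ref{stokes}) applied to $\beta_j$. Let $w_j$ be given by Lemma \ref{div} for $g_j$ and the zero set of $\phi_j$, and define
$$\eta_j=\tau+\delta\beta_j+w_j/\phi_j.$$
Then $\eta_j$ is smooth and equals $\tau$ on $\partial\D_R$, which together with (a) gives (1). By construction,
\begin{equation}\label{eta}
\re\Big(\phi_j\big((\eta_j)_{\zb}-(\xi_j)_z(\xi_j)_{\zb}\big)\Big)-\kappa|\phi_j||(\xi_j)_{\zb}|^2=\delta|\phi_j|^2.
\end{equation}

To check (2), we drop the index $j$. Uniformly on $\DR$ and for $|s|\leq t^3$,
$$\mu^{t,s}=\frac{t\xi_{\zb}+t^2\eta_{\zb}+s\sigma_{\zb}}{1+t\xi_z+t^2\eta_z+s\sigma_z}=t\xi_{\zb}+t^2(\eta_{\zb}-\xi_z\xi_{\zb})+O(t^3).$$
From (c) and (\ref{eta}),
\begin{equation}\label{expand}
\re(\phi\mu^{t,s})-\kappa|\phi||\mu^{t,s}|^2=\delta t^2|\phi|^2+O(t^3).
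\end{equation}
Fix an open neighbourhood $W$ of the zeros of $\phi$ on which $\xi=\sigma=0$ and $\eta_{\zb}=\delta\overline\phi$. Outside $W$, the function $|\phi|$ has a positive lower bound, so (\ref{expand}) is positive for small $t>0$. In $W$ we have $\mu^{t,s}=\delta t^2\overline\phi\,(1+O(t^2))$. There the left hand side of (\ref{expand}) equals $\delta t^2|\phi|^2(1+O(t^2))$, which for small $t>0$ is positive wherever $\phi\neq0$.
\end{proof}

\section{The Enneper surface}\label{enn}
Let $\omega=e^{i\pi/4}$. Up to a rotation and a dilation of $\R^3$, the Weierstrass-Enneper data of the Enneper surface is
$$\alpha_1=\omega-\overline\omega z^2,\qquad\alpha_2=i(\omega+\overline\omega z^2),\qquad\alpha_3=2z.$$
The squares $P_j=\alpha_j^2$ are
$$P_1=i-2z^2-iz^4,\qquad P_2=-i-2z^2+iz^4,\qquad P_3=4z^2,$$
and they form a minimal triple on $\DR$ for every $R>1$. We chose the rotation so that every $P_j(0)$ is purely imaginary. By (\ref{stokes}), this is necessary for condition (c) when the boundary variation is $1/z$.

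\subsection{A destabilizing variation}
To arrange (c), we use potentials. If $\psi$ is real and $\xi=2i\psi_z/\phi$, then
\begin{equation}\label{potential}
\phi\,\xi_{\zb}=2i\psi_{z\zb}\in i\R.
\end{equation}
Fix a smooth function $\chi:\R\to[0,1]$ that is $0$ on $(-\infty,1/2]$ and $1$ on $[3/4,\infty)$.

\begin{prop}\label{enneper}
Let $\kappa\geq1$. For all large $R$, there are smooth functions $\psi_j:\DR\to\R$, locally constant near the zeros of $P_j$, such that the functions $\xi_j=2i(\psi_j)_z/P_j$ equal $1/z$ for $|z|\geq3R/4$ and form a $\kappa$-destabilizing variation of $(P_1,P_2,P_3)$.
\end{prop}
\begin{proof}
Let $\alpha=a_0+a_1z+a_2z^2$ be one of the $\alpha_j$, and let $P=\alpha^2$. The zeros of $\alpha$ are simple. They are either two antipodal points of the unit circle or the single point $0$. Write
$$\frac\alpha z=v_++v_-,\qquad v_+=a_1+a_2z,\qquad v_-=\frac{a_0}z.$$
Since $a_0^2$ is purely imaginary, the real functions
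$$\psi_+=\im\int_0^z\alpha v_+\,d\zeta,\qquad\psi_-=\im(a_0^2)\log|z|+\im\Big(a_0a_1z+\frac{a_0a_2}2z^2\Big)$$
satisfy $2i(\psi_\pm)_z=\alpha v_\pm$. Let $R\geq4$. For each zero $p$ of $\alpha$, define the log cut-off
$$\chi_p(z)=\chi\Big(\frac{-\log|z-p|}{\log R}\Big).$$
It is $1$ for $|z-p|\leq R^{-3/4}$ and $0$ for $|z-p|\geq R^{-1/2}$. The supports of the $\chi_p$ are disjoint and lie in $\D_{R/2}$. We set
$$\psi=\psi_++\chi(|z|/R)\,\psi_--\sum_p\chi_p\cdot\big(\psi_+-\psi_+(p)\big),\qquad\xi=\frac{2i\psi_z}{P}.$$
Then $\psi$ is constant near each $p$, and $\xi=(v_++v_-)/\alpha=1/z$ for $|z|\geq3R/4$. Together with (\ref{potential}), this gives (a), (b) and (c).

It remains to prove (d). Put $v=\alpha\xi$ and
$$u=v-v_+=\frac{2i(\psi-\psi_+)_z}\alpha.$$
The function $u$ is smooth on $\DR$. We claim that, as $R\to\infty$,
\begin{equation}\label{small}
\int_{\D_R}|\nabla u|^2=O(1/\log R).
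\end{equation}
The support of $u$ lies in the annulus $R/2\leq|z|\leq R$ and the disks $|z-p|\leq R^{-1/2}$.

On the annulus, $u=0$ if $\alpha=\alpha_3$. Otherwise $|\alpha|$ is comparable to $R^2$, we have $\alpha'=O(R)$, and the derivatives of order $k\leq2$ of $\chi(|z|/R)\psi_-$ are $O(R^{2-k})$. Hence $|\nabla u|=O(R^{-2})$, and the annulus contributes $O(R^{-2})$.

On the disk about $p$, write $\rho=|z-p|$ and
$$u=-\chi_pv_+-2i(\chi_p)_z\,h,\qquad h=\frac{\psi_+-\psi_+(p)}\alpha.$$
The gradient of $\psi_+$ vanishes at $p$, and $|\alpha|$ is comparable to $\rho$. So $h=O(\rho)$ and $\nabla h=O(1)$. For $k=1,2$, the derivatives of order $k$ of $\chi_p$ are $O(\rho^{-k}/\log R)$, and they are supported where $R^{-3/4}\leq\rho\leq R^{-1/2}$. The contribution of the disk is therefore at most a constant times
$$\frac1R+\frac1{(\log R)^2}\int_{R^{-3/4}}^{R^{-1/2}}\frac{d\rho}\rho=O(1/\log R).$$
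This proves (\ref{small}).

We now compute $\mathcal G_\kappa(P,\xi)$. Differentiating $v=\alpha\xi$, we find
$$|P||\xi_{\zb}|^2=|v_{\zb}|^2,\qquad P\xi_z\xi_{\zb}=v_zv_{\zb}-\frac14P'(\xi^2)_{\zb}.$$
Also $v_z=a_2+u_z$ and $v_{\zb}=u_{\zb}$. On $\partial\D_R$ we have $u=a_0/z$ and $\xi=1/z$, so (\ref{stokes}) gives
$$\int_{\D_R}u_{\zb}=\pi a_0,\qquad\int_{\D_R}P'(\xi^2)_{\zb}=\pi P''(0).$$
Using (\ref{small}), we conclude that
$$\mathcal G_\kappa(P,\xi)=\pi\re(a_0a_2)-\frac\pi4\re P''(0)+O(\kappa/\log R).$$
The values of $a_0a_2$ for $\alpha_1,\alpha_2,\alpha_3$ are $-1,-1,0$, and the numbers $P_j''(0)$ sum to zero. Therefore
$$\sum_{j=1}^3\mathcal G_\kappa(P_j,\xi_j)=-2\pi+O(\kappa/\log R),$$
which is negative for large $R$.
\end{proof}

\subsection{General Riemann surfaces}
We needed the $P_j$ to be squares only for the computation above. Definition \ref{destab} makes no reference to square roots, and this lets us perturb.

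\begin{prop}\label{transplant}
Suppose that $\dim\QD(S)\geq5$, and let $\kappa\geq1$. There are $\phi_1,\phi_2,\phi_3\in\QD(S)$ with sum zero, and a coordinate disk $\DR\subset S$ on which they form a minimal triple that has a $\kappa$-destabilizing variation.
\end{prop}
\begin{proof}
Take five linearly independent elements of $\QD(S)$. In a coordinate chart, their Wronskian is not identically zero. Choose a point where it does not vanish, and translate the coordinate to get a coordinate $w$ centered at that point. Taking linear combinations, we get $q_0,\dots,q_4\in\QD(S)$ with
$$q_k=(w^k+O(w^5))\,dw^2.$$
Fix $R$ and $\psi_j$ as in Proposition \ref{enneper}. For small $\epsilon>0$, use the coordinate $z=w/\epsilon$, in which
$$\epsilon^{-k-2}q_k=\big(z^k+O(\epsilon^{5-k}z^5)\big)dz^2\qquad\text{on }\D_{2R}.$$
Writing $P_j=\sum_kc_{jk}z^k$, we define
$$\phi_j^\epsilon=\sum_{k=0}^4c_{jk}\,\epsilon^{-k-2}q_k\in\QD(S).$$
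These differentials sum to zero. The $4$-jet of $\phi_j^\epsilon$ at $z=0$ is $P_j$, and $\phi_j^\epsilon\to P_j$ uniformly on $\D_{2R}$ as $\epsilon\to0$. In particular, they form a minimal triple on $\DR$ for small $\epsilon$.

Since $\phi_j^\epsilon(0)=P_j(0)$, we can set
$$\psi_j^\epsilon=\psi_j+\chi(|z|/R)\,\im\int_0^z\frac{\phi_j^\epsilon(\zeta)-P_j(\zeta)}\zeta\,d\zeta,\qquad\xi_j^\epsilon=\frac{2i(\psi_j^\epsilon)_z}{\phi_j^\epsilon}.$$
Let $W_j\subset\D_{R/2}$ be an open neighbourhood of the zeros of $P_j$ on which $\psi_j$ is locally constant. For small $\epsilon$, it contains all zeros of $\phi_j^\epsilon$ in $\DR$, and $\xi_j^\epsilon=0$ on $W_j$. This gives (b). We have $\xi_j^\epsilon=1/z$ for $|z|\geq3R/4$, which gives (a), and (c) follows from (\ref{potential}). Finally, $\xi_j^\epsilon\to\xi_j$ in $C^1(\DR)$, so (d) holds for small $\epsilon$.
\end{proof}

\section{Convexity}\label{conv}
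Throughout this section, $\dim\T(S)\geq5$.

\subsection{The three balls}\label{three}
Fix $X\in\T(S)$ and $\ell>0$. We change the basepoint so that $X=[0]$, and set $\kappa=\coth2\ell$. Let $\phi_1,\phi_2,\phi_3$ be given by Proposition \ref{transplant}, and put
$$B_j=B(\phi_j,\ell),\qquad\mathbf B=B_1\cap B_2\cap B_3.$$
For a $C^1$ path $c$ in $\mathbf B$ starting at $X$, the three numbers $\re\langle\phi_j,c'(0)\rangle$ are non-negative by Lemma \ref{support}, and they sum to zero. Hence
\begin{equation}\label{hyper}
\re\langle\phi_1,c'(0)\rangle=0.
\end{equation}

Now take the maps $f_j^{t,s}$ from Proposition \ref{upgrade}. For $(t,s)$ near $(0,0)$ they are $C^1$-close to the identity, so they are orientation preserving embeddings. We extend their Beltrami forms by zero to $S$. By Lemma \ref{equiv},
$$Y(t,s):=[\mu_1^{t,s}]=[\mu_2^{t,s}]=[\mu_3^{t,s}].$$
The map $Y$ is smooth near $(0,0)$, and $Y(0,0)=X$. The vector $\partial_sY(0,0)$ is represented by $\sigma_{\zb}$, extended by zero, so
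\begin{equation}\label{transverse}
\re\langle\phi_1,\partial_sY(0,0)\rangle=1.
\end{equation}
Outside $\DR$, both sides of (\ref{pw}) vanish for $\mu_j^{t,s}$. We apply Proposition \ref{ball}(1) three times, using the representative $\mu_j^{t,s}$ for the ball $B_j$, and obtain
\begin{equation}\label{inside}
Y(t,s)\in\mathbf B\qquad\text{for }0<t<t_0,\ |s|\leq t^3.
\end{equation}

\begin{lem}\label{obstruction}
There is no $C^1$ map $V$ from a neighbourhood of $(0,0)\in\R^2$ to $T_X\T(S)$ such that
\begin{enumerate}
\item $\partial_sV(0,0)=\partial_sY(0,0)$, and
\item whenever $Y(t,s)\in\mathbf B$, the vector $V(t,s)$ is the initial velocity of a $C^1$ path in $\mathbf B$ starting at $X$.
\end{enumerate}
\end{lem}
\begin{proof}
Given such a $V$, set $F=\re\langle\phi_1,V\rangle$. By (\ref{hyper}) and (\ref{inside}), $F(t,s)=0$ for small $t>0$ and $|s|\leq t^3$. Thus $\partial_sF(t,0)=0$ for small $t>0$, and by continuity $\partial_sF(0,0)=0$. This contradicts (1) and (\ref{transverse}).
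\end{proof}

\begin{proof}[Proof of Theorem B]
Suppose that $\Psi(U\cap\mathbf B)$ is star-shaped about $\Psi(X)$, which we can take to be $0$. If $Y(t,s)\in U\cap\mathbf B$, then $u\mapsto\Psi^{-1}(u\Psi(Y(t,s)))$, $0\leq u\leq1$, is a $C^1$ path in $\mathbf B$ starting at $X$. Its initial velocity is
$$V(t,s)=(d\Psi_X)^{-1}\Psi(Y(t,s)).$$
This map $V$ contradicts Lemma \ref{obstruction}.
\end{proof}

\subsection{Proof of Theorem A}
We use the standard observation that holomorphic disks in a convex domain can be averaged.

\begin{proof}[Proof of Theorem A]
Suppose that $\Omega$ is convex, and that $\iota:\T(S)\to\Omega$ and $\pi:\Omega\to\T(S)$ are holomorphic with $\pi\circ\iota=\mathrm{id}$. For $Y\in\T(S)$ and $0\leq u\leq1$, set
$$c_Y(u)=\pi\big((1-u)\iota(X)+u\,\iota(Y)\big).$$
We claim that if a closed ball of radius $\ell$ contains $X$ and $Y$, then it contains the path $c_Y$. Let $Z$ be the center and $r=\tanh\ell$. With $Z$ as the basepoint, any point of the ball is $[\mu]$ for some $\mu$ with $\|\mu\|_\infty\leq r$, and we can form the holomorphic disk $\zeta\mapsto[\zeta\mu/r]$. So there are holomorphic maps $g_0,g_1:\D\to\T(S)$ with
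$$g_0(0)=g_1(0)=Z,\qquad g_0(r)=X,\qquad g_1(r)=Y.$$
The holomorphic map $\pi\circ((1-u)\,\iota\circ g_0+u\,\iota\circ g_1)$ sends $0$ to $Z$ and $r$ to $c_Y(u)$. The claim follows from Theorem \ref{royden}.

Consequently, $c_{Y(t,s)}$ lies in $\mathbf B$ whenever $Y(t,s)$ does. Its initial velocity is
$$V(t,s)=d\pi_{\iota(X)}\big(\iota(Y(t,s))-\iota(X)\big).$$
The map $V$ is smooth, and $\partial_sV(0,0)=\partial_sY(0,0)$ because $\pi\circ\iota=\mathrm{id}$. This contradicts Lemma \ref{obstruction}.
\end{proof}

For Corollary A, let $\T'\subset\T(\D)$ be the Weil-Petersson Teichm\"uller space or the space of symmetric homeomorphisms. These consist of the classes of Beltrami forms that are square integrable for the hyperbolic area, or that tend to zero at $\partial\D$, respectively. We recall the following facts (see \cite{TT}, \cite{GL}, and, for the last item, \cite{Ya}).
\begin{itemize}
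\item $\T'$ is a complex Banach manifold. The projection from the corresponding space of Beltrami forms and the inclusion $I:\T'\to\T(\D)$ are holomorphic.
\item $\T'$ contains the classes of all real analytic diffeomorphisms of the circle.
\item The Kobayashi distance of $\T'$ is the restriction of $d_T$.
\end{itemize}
We also use that closed Kobayashi balls in a convex domain of a Banach space are convex. See \cite{KRS} for bounded domains; the general case follows by exhausting with bounded convex subdomains.

\begin{proof}[Proof of Corollary A]
Carry out the construction of Section \ref{three} with $S=\D$ and $X=[0]$, taking $q_k=w^kdw^2$ in Proposition \ref{transplant}. The $\phi_j$ are then polynomials with no zeros on $\partial\D$. So $r|\phi_j|/\phi_j$ is real analytic near $\partial\D$, and the Beltrami equation has real analytic local solutions there. By Schwarz reflection, the center of $B_j$ is the class of a real analytic diffeomorphism of the circle. Hence $B_j\cap\T'$ is a closed Kobayashi ball in $\T'$. The forms $\mu_1^{t,s}$ are supported in a fixed compact subset of $\D$, so $Y$ is a smooth map into $\T'$.

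Suppose that $\Psi$ is a biholomorphism from $\T'$ to a convex domain, with $\Psi(X)=0$. Then $\Psi(\mathbf B\cap\T')$ is convex. As in the proof of Theorem B, the map
$$V(t,s)=d(I\circ\Psi^{-1})_0\,\Psi(Y(t,s))$$
contradicts Lemma \ref{obstruction}.
\end{proof}

\subsection{Geodesics and circumcenters}
From now on $\T(S)$ is finite dimensional. We use Teichm\"uller's theorems in the following form. Extremal maps are unique, and their Beltrami forms have constant modulus. The map
$$\QD(S)\to\T(S),\qquad q\mapsto\big[\tanh(\|q\|)\,|q|/q\big],\quad0\mapsto[0],$$
is a homeomorphism. It takes lines through the origin to geodesics, and it varies continuously with the basepoint. Any two points are joined by a unique geodesic.

\begin{lem}\label{open}
There is a point at distance less than $\ell$ from the centers of all three balls $B_j$.
\end{lem}
\begin{proof}
Take $Y(t,0)$ with $t>0$ small. By Proposition \ref{upgrade}(2) and (\ref{lambda}), the form $\mu_j^{t,0}$ gives a map from the center of $B_j$ to $Y(t,0)$ whose Beltrami form satisfies $|\lambda|\leq r$, with strict inequality on a set of positive measure. If the distance were $\ell$, this map would be extremal, and then $|\lambda|=r$ almost everywhere.
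\end{proof}

\begin{proof}[Proof of Theorem C]
Suppose that all three $B_j$ are geodesically convex. By Lemma \ref{open}, there is a non-empty open set of non-zero $q\in\QD(S)$ whose images in $\T(S)$ lie in $\mathbf B$. For each such $q$, the geodesic $u\mapsto[u|q|/q]$ stays in $\mathbf B$ for small $u\geq0$. By (\ref{hyper}),
$$0=\re\int_S\phi_1\frac{|q|}q=\frac d{du}\Big|_{u=0}\|q+u\phi_1\|.$$
So the norm is constant on a non-trivial segment in $\QD(S)$. By the equality case of the triangle inequality, the ratio of the two endpoints is positive almost everywhere. Being meromorphic, the ratio is constant, and it is $1$ because the norms agree. Thus the endpoints coincide, which is a contradiction.
\end{proof}

For Corollary C we need Earle's theorem \cite{E2}: the distance to a point $Z$ is $C^1$ away from $Z$, and its derivative at $X$ is $-\re\langle q,\cdot\rangle$, where $q$ is the unit differential at $X$ that points toward $Z$. We pass from a critical point that is not a minimum to non-uniqueness of minima by invariance of domain, as Sagman and Smillie do for minimal surfaces in \cite{SS}.

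\begin{proof}[Proof of Corollary C]
Suppose that, for some $\epsilon>0$, every triple of circumradius less than $\epsilon$ has a unique circumcenter. Since closed balls are compact, the circumcenter depends continuously on such triples. Let $\mathcal C$ be the set of tuples $(X,\phi_1,\phi_2,\phi_3)$, where the $\phi_j$ are holomorphic quadratic differentials at $X$ with sum zero, $\phi_1$ and $\phi_2$ are independent over $\R$, and $\ell:=\sum_j\|\phi_j\|<\epsilon$. It is a connected manifold of the same dimension as $\T(S)^3$. Let $E:\mathcal C\to\T(S)^3$ send a tuple to the three points at distance $\ell$ from $X$ in the directions $\phi_j$. Let $\mathcal M\subset\mathcal C$ be the closed set of tuples for which $X$ is a circumcenter of the image under $E$.

By Lemma \ref{open}, applied with $\ell<\epsilon$ and with the $\phi_j$ rescaled by a common positive factor, $\mathcal M\neq\mathcal C$. We reach a contradiction by showing that $\mathcal M$ is open and non-empty.

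Let $X$ be the circumcenter of three distinct points of circumradius less than $\epsilon$. By Earle's theorem, $0$ lies in the convex hull of the unit differentials that point from $X$ to the farthest of the three points. Suppose that no two of these differentials are opposite. Then all three points are farthest, and the three differentials are pairwise independent over $\R$. They satisfy a linear relation with positive coefficients, unique up to scale. Normalizing the relation gives a tuple in $\mathcal M$ that $E$ sends to the given triple.

For $c\in\mathcal M$, this construction applies to all triples near $E(c)$. It gives a continuous local section of $E$ that passes through $c$ and takes values in $\mathcal M$. By invariance of domain, $\mathcal M$ is open.

Finally, take $Z_1$ and $Z_2$ at a small distance $2\ell$, with midpoint $M$. By uniqueness of geodesics, any third point at distance $\ell$ from $M$ is at distance less than $2\ell$ from both $Z_1$ and $Z_2$. Push such a point slightly away from $M$ to get $Z_3$, keeping these two inequalities. Only $M$ is within $\ell$ of both $Z_1$ and $Z_2$, so the circumradius of the triple is larger than $\ell$, which is half of the diameter. Two farthest points therefore cannot lie in opposite directions from the circumcenter. The construction above then gives an element of $\mathcal M$.
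\end{proof}

\end{document}
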